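\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\O{\mathcal{O}}
\def\F{\mathcal{F}}
\def\E{\mathcal{E}}
\def\C{\mathcal{C}}
\def\K{\mathcal{K}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Syzygies of adjoint divisors on toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a vanishing theorem for the exterior powers of kernel bundles on
projective toric varieties, with arbitrary singularities and in any
characteristic. The hypotheses are bounds on intersection numbers with
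invariant curves. As an application, we extend the strong toric form of
Fujita's conjecture to higher syzygies: if $D$ has degree at least $n+1+p$ on
every invariant curve and $p\geq 3n+2$, then its adjoint line bundles satisfy
property $N_p$. The same holds for $p=0$ on simplicial toric varieties.
\end{abstract}

\maketitle

\section*{\bf Introduction}

This paper carries the numerical form of Fujita's conjecture on toric
varieties, due to Musta\c{t}\v{a} \cite{Mu}, from very ampleness to higher
syzygies. The divisors we consider are not assumed to be multiples of a line
bundle. All positivity is measured on the invariant curves.

Let $X$ be a projective toric variety of dimension $n\geq1$ over an
algebraically closed field $k$. By a \emph{divisor} we mean an invariant
$\QQ$-Cartier $\QQ$-divisor, and by an invariant curve we mean an integral one.
For a nef Cartier divisor $L$, let $M_L$ be the kernel of the evaluation map
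$H^0(L)\otimes\O_X\to\O_X(L)$. Most of the paper is devoted to the following
vanishing theorem.

\begin{theorem}\label{vanishing}
Let $A$ be a divisor with $(A\cdot C)\geq1$ for every invariant curve $C$. Let
$L$ be a Cartier divisor such that $L-\ell A$ is nef for some integer
$\ell\geq2n+2$, and put $b=\max\{n+1,\,4n+3-\ell\}$. If $q\geq0$ and $B$ is a
divisor such that $B-(b+q-2)A$ is nef, then
$$H^i(\wedge^qM_L\otimes\O_X(\lfloor B\rfloor))=0\quad\text{for every }i\geq1.$$
In particular, if $\ell\geq3n+2$, it is enough that $B-(n+q-1)A$ be nef.
\end{theorem}

The coefficient $n+q-1$ cannot be lowered, already on $\PP^n$.

Recall that a globally generated line bundle $L$ satisfies $N_p$ if its section
ring is generated in degree one and the first $p$ steps in the minimal
resolution of its ideal are linear, starting with quadrics. Mukai's conjecture
predicts $N_p$ for $K_X+mA$ when $A$ is an ample line bundle on a smooth variety
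and $m\geq n+2+p$. In characteristic zero, bounds of this form were proved by
Ein and Lazarsfeld \cite{EL} for very ample $A$, and by Bangere and Lacini
\cite{BL} for globally generated $A$. Counterexamples to the general conjecture
are announced in \cite{CM}.

On a toric variety one expects intersection numbers to replace multiples.
Suppose that $K_X\leq D'\leq0$ and that $D+D'$ is Cartier. If
$X\not\simeq\PP^n$, then $D+D'$ is globally generated when $(D\cdot C)\geq n$
for all invariant curves, and very ample when $(D\cdot C)\geq n+1$. This is
Theorem~0.3 in \cite{Mu} for $X$ smooth and $D$ integral. The singular case is
due to Fujino \cite{Fj1} and Payne \cite{Pa}, and Gonz\'alez and Zhu \cite{GZ}
extended it to jets. The corresponding statement for syzygies is the following.

\begin{conjecture}\label{conj}
With $D$ and $D'$ as above, if $(D\cdot C)\geq n+1+p$ for every invariant curve
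$C$, then $D+D'$ satisfies $N_p$.
\end{conjecture}

Hering, Schenck and Smith \cite{HSS} proved, in characteristic zero, that the
$(n-1+p)$-th power of an ample line bundle on a toric variety satisfies $N_p$.
They obtained a similar result for adjoint bundles of sums of sufficiently
positive line bundles. Their method needs such a decomposition into line
bundles. Without one, Gubeladze \cite{Gu} proved $N_0$ for $L$ when
$(L\cdot C)\geq4n(n+1)$, and Haase and Hofmann \cite{HH} halved this bound. Our
main result proves Conjecture~\ref{conj} for all $p\geq3n+2$, and for $p=0$ in
the simplicial case.

\begin{theorem}\label{main}
Let $D$ and $D'$ be divisors on $X$ such that $K_X\leq D'\leq0$ and $L=D+D'$ is
Cartier, and let $p\geq0$.
\begin{enumerate}
\item If $(D\cdot C)\geq n+1+\max\{p,\,3n+2\}$ for every invariant curve $C$,
then $L$ satisfies $N_p$.
\item If $D'=0$ and $(L\cdot C)\geq\max\{n+p,\ 2n+1+p/2\}$ for every invariant
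curve $C$, then $L$ satisfies $N_p$.
\item If $X$ is simplicial and $(D\cdot C)\geq n+1$ for every invariant curve
$C$, then $L$ satisfies $N_0$.
\end{enumerate}
\end{theorem}

By (2), for $p\geq2n+2$ every $n$-dimensional lattice polytope whose edges have
lattice length at least $n+p$ satisfies $N_p$. This is within one of the bound
of \cite{HSS} for dilated polytopes. Part (3) replaces very ampleness by
projective normality in Musta\c{t}\v{a}'s theorem, with the same numerical
hypothesis. We do not prove Conjecture~\ref{conj} for $1\leq p\leq3n+1$, nor for
$p=0$ on nonsimplicial varieties.

\medskip

As in \cite{GP} and \cite{HSS}, the proof of Theorem~\ref{vanishing} is an
induction on $q$ based on a Castelnuovo--Mumford type lemma. We make $A$ Cartier
by pulling back along a multiplication map, as in \cite{Fj2}. The usual lemma
then uses all the sections of the pull-back of $L$, while we may use only those
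which come from $X$. So we have to round points of a polytope to lattice points,
in such a way that nearby roundings differ by a sequence of steps, each of which
fits in the polytope of $A$. We do this with a cubical complex. It is in the
spirit of the cellular resolutions of \cite{BS}, and it plays the role of the
Koszul complex of the enlarged diagonal in \cite{BL}.

The first section fixes notation and proves a covering property, which gives the
case $q=1$. In the second section we construct roundings from certain local
data. In the third we assemble them into a continuous family. The vanishing
theorem is proved in the fourth section, and Theorem~\ref{main} in the last one.

\section{Polytopes with long edges}

Our reference for toric varieties is \cite{Fu}. Let $M$ be the lattice of
characters, $N$ its dual and $\Delta$ the fan of $X$. A nef divisor $B$ has a
polytope $P_B\subset M_\RR$, and we put $\psi_B(\xi)=\min_{P_B}\xi$ for
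$\xi\in N_\RR$. Both are additive in $B$. Nef Cartier divisors are globally
generated and have no higher cohomology.

Throughout Sections 1--4 we fix a divisor $A$ with $(A\cdot C)\geq1$ for all
invariant curves. It is ample by \cite[Theorem~3.2]{Mu}, and every edge of
$Q=P_A$ has lattice length at least one. A vertex $v$ of $Q$ determines a vertex
$B_v$ of $P_B$ for every nef $B$. If $v$ and $v'$ are the ends of an edge, then
$B_v-B_{v'}$ is parallel to this edge. If $B$ is Cartier, then $B_v\in M$.

For $\xi\in N_\RR$, the affine function $h_\xi=\xi-\psi_A(\xi)$ is nonnegative
on $Q$. We call its zero set in $Q$ the \emph{bottom face}. Every vertex is
joined to the bottom face by an edge path along which $h_\xi$ strictly
decreases. The face of $P_B$ on which $\xi$ is minimal is the convex hull of the
$B_v$ with $v$ in the bottom face.

The next lemma uses the radial isotropic position of Barthe \cite{Ba} and
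Forster \cite{Fo}.

\begin{lemma}\label{zonotope}
Let $e_1,\ldots,e_m\in M$ span a subspace $U$. Let $\lambda\in\RR^m$ lie in the
convex hull of the indicator vectors of the bases of $U$ among the $e_i$. Then
every translate in $U$ of $\sum_i\lambda_i[-\frac12,\frac12]e_i$ meets $M$.
\end{lemma}

\begin{proof}
By compactness, we may assume that $\lambda$ is in the relative interior of this
convex hull. The Cauchy--Binet formula gives
$$f(s):=\log\det\sum_i\exp(s_i)\,e_i\otimes e_i
=\log\sum_{\beta}\det(\beta)^2\exp\Big(\sum_{i\in\beta}s_i\Big),$$
where $\beta$ runs over the bases. By the moment map theorem
\cite[Section~4.2]{Fu}, there is $s$ with $\nabla f(s)=\lambda$. Give $U$ the
Euclidean structure for which $\sum\exp(s_i)e_i\otimes e_i$ is the identity.
Then $\lambda_i=\exp(s_i)|e_i|^2$, so that
$$u=\sum_i\lambda_i\frac{\langle u,e_i\rangle}{|e_i|^2}\,e_i
\quad\text{for every }u\in U.$$
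If $u$ joins a given point of $U$ to a nearest point of $M\cap U$, then
$|\langle u,e_i\rangle|\leq|e_i|^2/2$ for all $i$.
\end{proof}

\begin{proposition}\label{covering}
Let $L$ be a nef Cartier divisor and $D\geq L$ a divisor such that $D-nA$ is
nef. Suppose that $D=L$ or that $X$ is simplicial. If $B-nA$ is nef, then
$$P_L+P_B\subset(P_D\cap M)+P_B.$$
\end{proposition}

\begin{proof}
We may assume that $B=nA$. Put $R=D-nA$ and let $x\in P_L+nQ\subset2nQ+P_R$. For
an edge $E$ of $Q$, let $m_E$ be its midpoint and $e_E$ a primitive vector
parallel to it. Let $\mathcal I$ be the convex hull of the indicator vectors of
the sets of edges with independent directions, and write
$|\lambda|=\sum\lambda_E$. Among the expressions
$$x=\sum_E2\lambda_Em_E+a+\rho,\qquad
\lambda\in\mathcal I,\quad a\in2(n-|\lambda|)Q,\quad\rho\in P_R,$$
choose one with $|\lambda|$ maximal. By linear programming duality, there is
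$\xi\in N_\RR$ such that this triple maximizes
$|\lambda|-\xi(\sum2\lambda_Em_E+a+\rho)$ among all triples, with sum no longer
required to be $x$. Hence $a$ and $\rho$ lie in the faces on which $\xi$ is
minimal, and $\lambda$ maximizes $\sum\lambda_E(1-2h_\xi(m_E))$ on $\mathcal I$.

Let $\mathcal A$ be the set of edges with $2h_\xi(m_E)<1$, and $U$ the span of
their directions. An optimal independent set meets $\mathcal A$ in a basis of
$U$, so Lemma~\ref{zonotope} applies to $\lambda|_{\mathcal A}$. The other edges
in the support of $\lambda$ form a set $\mathcal B$. They satisfy
$2h_\xi(m_E)=1$ and are not parallel to $U$. For $E\in\mathcal B$, write
$E=[v_E,v'_E]$ with $h_\xi(v_E)\leq h_\xi(v'_E)$. Following descending paths, we
see that $\mathcal A$ and the bottom vertices form a connected graph containing
all the $v_E$. Fix a vertex $v_0$ of this graph.

For $|s_E|\leq1/2$ and $0\leq t_E\leq1$, the point
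$$y=\sum_{E\in\mathcal A}\lambda_E(m_E+s_Ee_E)
+\sum_{E\in\mathcal B}\lambda_E\big(v_E+t_E(v'_E-v_E)\big)+\frac a2+\rho$$
satisfies $y\in P_D$ and $x-y\in nQ$. It is enough to choose the $t_E$ so that
$y\in L_{v_0}+U$, since Lemma~\ref{zonotope} then gives $s_E$ for which
$y\in M$. If $D=L$, we take all $t_E=0$.

Suppose that $X$ is simplicial, so that $Q$ is simple. Adding the edges of our
connected graph one at a time, we see that it lies in a face $F$ whose direction
is $U$. Every $E\in\mathcal B$ leaves exactly one of the facets containing $F$.
Let $\zeta$ be the inner normal of such a facet. Since $x\in P_L+nQ$ and
$L\leq D$, we have
$$\sum_{E\in\mathcal B}\lambda_E\,\zeta(v'_E-v_E)=\zeta(x)-\psi_{D+nA}(\zeta)
\geq\psi_L(\zeta)-\psi_D(\zeta)\geq0.$$
We can therefore choose the $t_E$ for the edges leaving this facet so that
$\zeta(y)=\psi_L(\zeta)$. Doing this for every facet containing $F$, we get
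$y\in L_{v_0}+U$.
\end{proof}

\section{Cubes and frames}

In this section and the next one we fix a Cartier divisor $L$ and an integer $b$
such that
\begin{equation}\label{standing}
b\geq n+1,\qquad L-(2n+2)A\ \text{ and }\ L+(b-4n-3)A\ \text{ are nef}.
\end{equation}
We put $P=P_L$. All homology has coefficients in $k$. The \emph{degree} of a
$0$-chain is the sum of its coefficients.

A \emph{half-edge} $w$ is an edge of $Q$ together with one of its ends $v_w$.
Let $e_w\in M$ be the primitive vector pointing from $v_w$ along the edge. The
segment $I_w=[v_w,v_w+e_w]$ is contained in the edge. Let $\cH$ be the set of
half-edges and $\cH^*$ a second copy of it.

A \emph{cube} is a pair $(y,T)$, with $y\in M$ and $T\subset\cH\sqcup\cH^*$,
such that $y+\sum_{w\in T'}e_w\in P$ for all $T'\subset T$. Its dimension is
$|T|$. The cubes are the basis of a chain complex, with
$$\partial(y,T)=\sum_{w\in T}\pm\big((y+e_w,T\setminus w)-(y,T\setminus w)\big)$$
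and the usual Koszul signs. The \emph{label} of a cube is
$z(y,T)=y+\sum_{w\in T}(v_w+e_w)$. It exceeds the label of each facet of the
cube by a point of $Q$, namely $v_w$ or $v_w+e_w$.

If $B-A$ is nef and $x\in M_\RR$, let $\Gamma(x,B)$ be the graph formed by the
cubes with $|T|\leq1$ and $x-z(y,T)\in P_{B-|T|A}$. Its vertices are the lattice
points of $P\cap(x-P_B)$. We write $\Gamma(x)=\Gamma(x,bA)$. Our aim is to
construct distinguished classes of degree one in $H_0(\Gamma(x))$.

For $S\subset\cH$, let $U_S$ be the span of the $e_w$ with $w\in S$. Consider
the graph formed by all vertices of $Q$ and the edges parallel to $U_S$. A
\emph{frame} is a pair $(S,V)$ such that $|S|\leq\dim U_S+1$ and $V$ is the
vertex set of a connected component of this graph, with $v_w\in V$ for all
$w\in S$. A \emph{base point} of the frame is a point $y\in M\cap(L_v+U_S)$,
where $v\in V$. This condition does not depend on $v$. We say that a pair
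$(S,V)$, not necessarily a frame, \emph{fits} $x$ if
\begin{equation}\label{fit}
x\in\sum_{w\in S}(2v_w+e_w)+(3n+3-2|S|)\conv(V)+P_{L+(b-3n-3)A}.
\end{equation}

\begin{proposition}\label{classes}
To each frame $(S,V)$ which fits $x$ and each base point $y$, one can attach a
class $\kappa_x(S,V,y)\in H_0(\Gamma(x))$ of degree one, with the following
properties.
\begin{enumerate}
\item[(i)] The class is unchanged if $y$ is replaced by $y+e_w$, with $w\in S$.
\item[(ii)] Suppose that $|S|=\dim U_S$, that $f\in\cH\setminus S$ has
$v_f\in V$, and that $(S\cup f,V)$ also fits $x$. If $(S\cup f,V')$ is the frame
with $V'\supset V$, then $\kappa_x(S,V,y)=\kappa_x(S\cup f,V',y)$.
\item[(iii)] If $x'$ is close enough to $x$, then $\Gamma(x')\subset\Gamma(x)$.
If, moreover, the frame fits both points, then $\kappa_{x'}(S,V,y)$ maps to
$\kappa_x(S,V,y)$.
\end{enumerate}
\end{proposition}

We first describe $H_0(\Gamma(x))$ in a way that lets us work with one linear
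function at a time. Let $\Sigma$ be the refinement of $\Delta$ cut out by the
hyperplanes $\xi(v)=\xi(v')$, for all pairs of distinct vertices of $Q$. For
$\tau\in\Sigma$, let $\K_\tau(x)$ be the subcomplex spanned by the cubes with
\begin{equation}\label{below}
\xi(x-z(y,T))\geq(b-|T|)\psi_A(\xi)\quad\text{for all }\xi\in\tau.
\end{equation}
We have $\K_\tau(x)\subset\K_{\tau'}(x)$ when $\tau'$ is a face of $\tau$. For
any family of complexes $\C=(\C_\tau)$ with such inclusions, consider the total
\v{C}ech complex, whose term of homological degree $j$ is
$$\prod_{i\geq0}\ \prod_{\tau_0\supsetneq\cdots\supsetneq\tau_i}
(\C_{\tau_i})_{i+j}.$$
We denote its zeroth homology by $\HH(\C)$. Note that $i\leq n$, and that
$i\leq n-1$ unless $\tau_i=0$. The components with $i=0$ of a $0$-cycle all have
the same degree, which we call the degree of its class.

\begin{lemma}\label{cech}
The natural map $H_0(\Gamma(x))\to\HH(\K(x))$ is an isomorphism, and it
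preserves degrees.
\end{lemma}

\begin{proof}
Both sides depend only on finitely many rational linear inequalities in $x$, so
we may assume that $x$ is rational. Refine $M$ so that it contains $x$ and the
vertices of $Q$, and filter the total complex by the dimension of the cubes. The
contribution of $(y,T)$ computes the part of weight $x-z(y,T)$ in the cohomology
of $(b-|T|)A$, pulled back to the toric variety of $\Sigma$.

If $|T|\leq b$, this divisor is nef. The contribution is then $k$, in \v{C}ech
degree zero, if $x-z(y,T)\in(b-|T|)Q$, and it is zero otherwise. So the
subcomplex given by $|T|\leq b$ has zeroth homology $H_0(\Gamma(x))$. The
quotient lies in homological degrees at least $b+1-n\geq2$.
\end{proof}

We now fix a frame $(S,V)$ with a base point $y$. For $\tau\in\Sigma$ and $\xi$
in its relative interior, put $c=\min_Vh_\xi$. Let $G_\tau$ be the subgraph of
the graph of $Q$ induced on the vertices with $h_\xi\leq c$. It is connected, it
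contains the bottom vertices, and it meets $V$. Let $Q^\tau$ be its convex hull
and $\cH^*_\tau\subset\cH^*$ the set of its half-edges. Let $Z_\tau$ be the face
of $P_{L-(2n+2)A}$ on which $\xi$ is minimal. These objects depend only on
$\tau$, and they can only grow when $\tau$ is replaced by a face.

Put $d=2n+2-|S|$ and $W=S\sqcup\cH^*_\tau$. For $T\subset W$ write
$T^*=T\cap\cH^*$, and if $|T^*|\leq d$ define
$$\Pi_T=\sum_{w\in T}v_w+\sum_{w\in S\setminus T}I_w
+(d-|T^*|)Q^\tau+Z_\tau\ \subset\ P.$$
Let $\phi:\RR^W\to M_\RR$ take the basis vector $\mathbf 1_w$ to $e_w$. We let
$\C_\tau$ be the chain complex of the cubical subcomplex of $\RR^W$ with cells
$$(m,T),\qquad m\in\ZZ^W,\quad|T^*|\leq d,\quad y+\phi(m)\in\Pi_T.$$
These cells do form a subcomplex, since
$\Pi_T+\{0,e_w\}\subset\Pi_{T\setminus w}$ for $w\in T$. Sending $(m,T)$ to
$(y+\phi(m),T)$ defines a map to the complex of cubes. We denote the resulting
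family by $\C(S,V,y)$.

In the situation of (ii) we need one more family, $\C^f$. It is defined by the
same formulas for the set $S\cup f$, so that $d=2n+1-|S|$, with two
modifications. The graph $G_\tau$ is the one given by $V$ rather than by $V'$,
and $I_f$ is replaced by $\conv(I_f\cup Q^\tau)$.

\begin{lemma}\label{acyclic}
The complexes $\C_\tau$ and $\C^f_\tau$ have $H_0=k$ and $H_i=0$ for
$1\leq i\leq n$.
\end{lemma}

\begin{proof}
We treat the two cases together. With $u=\dim U_S$, we have $d\geq2n+1-u$ in
both. Attach to each $w\in W$ a polytope $N_w\supset I_w$. It is $I_w$ for
$w\in S$, it is $Q^\tau$ for $w\in\cH^*_\tau$, and it is $\conv(I_f\cup Q^\tau)$
for $w=f$. Translate $Q$ and $P$ so that $v_0=0$ and $L_{v_0}=0$ for some
$v_0\in V$. The vertices in $V$ and in $G_\tau$ are joined to $v_0$ by edges
parallel to the image of $\phi$. Hence this image contains $y$, $Z_\tau$ and all
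the $N_w$.

Let $Y$ be the toric variety with character lattice $\frac1r\ZZ^W$ given by the
normal fan of $\phi^{-1}(Z_\tau+\sum_wN_w)$, where $r$ is sufficiently
divisible. Then $Y\simeq Y_0\times T_0$, where $T_0$ is a torus and $Y_0$ is
projective of dimension at most $n$. The inverse images under $\phi$ of $N_w$
and of $\Pi_\emptyset-y$ define globally generated line bundles $\mathcal N_w$
and $\mathcal L$ on $Y$. Choose $\tilde v_w\in\frac1r\ZZ^W$ over $v_w$, and put
$$g_w=\chi^{\tilde v_w}(\chi^{\mathbf 1_w}-1)\in H^0(Y,\mathcal N_w).$$
Let $\mathcal G$ be the Koszul complex of the $g_w$, tensored by $\mathcal L$.
Let $\mathcal G'$ be the subcomplex formed by the summands indexed by the sets
$T$ with $|T^*|\leq d$. Such a summand is the globally generated line bundle
given by $\Pi_T-y-\sum_{w\in T}v_w$, so it has no higher cohomology. To its
section $\chi^{m'}$ we assign the weight $m=m'+\sum_{w\in T}\tilde v_w$. The
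class of $m$ modulo $\ZZ^W$ grades both complexes, and the part of class zero in
$H^0(Y,\mathcal G')$ is the complex in the statement.

We claim that the $g_w$ have no common zero outside the open torus. A boundary
orbit is given by a nonzero linear function $\zeta$ on the image of $\phi$. It
is enough to find $w$ such that exactly one end of $I_w$ lies in the face of
$N_w$ on which $\zeta$ is minimal. If $\zeta(e_w)\neq0$ for some $w\in S$, we
take this $w$. If $\zeta$ is not constant on the connected graph $G_\tau$, we
take a half-edge leading from a vertex where $\zeta$ is minimal to one where it
is not. In the remaining case $\zeta$ vanishes on $V$ and on $G_\tau$. Then we
must be in the case of $\C^f$, with $\zeta(e_f)\neq0$, and we take $w=f$.

On the torus the $g_w$ form a regular sequence. Therefore $\mathcal G$ resolves
the structure sheaf of the finite scheme with ring $k[\frac1r\ZZ^W/\ZZ^W]$. The
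part of class zero in this ring is $k$.

It remains to compare $\mathcal G'$ with $\mathcal G$. Filter
$\mathcal G/\mathcal G'$ by $|T^*|$. The graded pieces lie in homological
degrees at least $d+1$, and their homology sheaves are supported on the common
zero locus $Y'$ of the $g_w$ with $w\in S$. Choose $u$ elements of $S$ with
independent directions. Their segments define a dominant toric morphism
$Y_0\to(\PP^1)^u$, and each fiber of $Y'\to T_0$ lies in a fiber of this
morphism over a point of the open orbit. So $Y'$ is proper over the affine
variety $T_0$, with fibers of dimension at most $n-u$. Coherent sheaves
supported on $Y'$ thus have no cohomology above degree $n-u$. It follows that
the hyperhomology of $\mathcal G/\mathcal G'$ lies in degrees at least
$d+1-(n-u)\geq n+2$. Hence $\mathcal G'$ and $\mathcal G$ have the same
hyperhomology in degrees at most $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{classes}]
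The poset $\Sigma$ has a least element, and its chains have length at most $n$.
By Lemma~\ref{acyclic} and the spectral sequence of the double complex, the
degree gives isomorphisms $\HH(\C(S,V,y))\simeq k$ and $\HH(\C^f)\simeq k$.

We show next that the cells of $\C_\tau$ of dimension at most $n$ map to
$\K_\tau(x)$. By continuity, it is enough to check \eqref{below} for $\xi$ in
the relative interior of $\tau$. Put $\gamma_w=h_\xi(v_w)+h_\xi(v_w+e_w)$. For
$w\in S$ we have $I_w\subset\conv(V)$, hence $h_\xi\leq\gamma_w-c$ on $I_w$. On
$Q^\tau$ we have $h_\xi\leq c$. So if $z$ is the label of the image of $(m,T)$
and $|T|\leq n$, then
\begin{align*}
\xi(z)-|T|\psi_A(\xi)-\psi_L(\xi)
&\leq\sum_{w\in S}\gamma_w-|S\setminus T|\,c+(d+|T^*|)\,c\\
&\leq\sum_{w\in S}\gamma_w+(3n+2-2|S|)\,c.
\end{align*}
By \eqref{fit}, this is at most $\xi(x)-b\psi_A(\xi)-\psi_L(\xi)$, as required.

The same holds for $\C^f$. Indeed, $h_\xi(v_f)\geq c$, so $h_\xi\leq\gamma_f$ on
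$\conv(I_f\cup Q^\tau)$. The upper bound becomes
$\gamma_f+\sum_{w\in S}\gamma_w+(3n+1-2|S|)c$, and we use that $(S\cup f,V)$
fits $x$.

In homological degrees at most one, the total complex involves cells of
dimension greater than $n$ only for $\tau=0$, where \eqref{below} is automatic.
We therefore get maps from $\HH(\C(S,V,y))$ and from $\HH(\C^f)$ to
$\HH(\K(x))\simeq H_0(\Gamma(x))$. We define $\kappa_x(S,V,y)$ as the image of
the class of degree one under the first map.

Replacing $y$ by $y+e_w$, with $w\in S$, only translates the cells by
$-\mathbf 1_w$. This proves (i). For (ii), note that the graph $G_\tau$ given by
$V'$ is contained in the one given by $V$, and that $2n+1-|S|\geq n+1$. Hence
all cells of dimension at most $n+1$ in $\C(S,V,y)$ and in $\C(S\cup f,V',y)$
belong to $\C^f$. Both classes are thus the image of the class of degree one in
$\HH(\C^f)$. Finally, there are finitely many cubes, and the conditions
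\eqref{below} are closed in $x$. So $\K_\tau(x')\subset\K_\tau(x)$ for all
$\tau$ when $x'$ is close to $x$, which proves (iii).
\end{proof}

\section{A continuous family of classes}

We keep the assumptions \eqref{standing} and put $\Omega=P+bQ$.

\begin{proposition}\label{family}
There are classes $\kappa(x)\in H_0(\Gamma(x))$ of degree one, for $x\in\Omega$,
with the following property. For every $x$, and every $x'\in\Omega$ close enough
to $x$, the inclusion $\Gamma(x')\subset\Gamma(x)$ takes $\kappa(x')$ to
$\kappa(x)$.
\end{proposition}

\begin{proof}
We construct such classes along a map $\Psi:N_\RR\to\Omega$ of degree one, and
then push them forward.

\smallskip
\emph{Step 1. Bases.}
Order the set $\cH$. For $J\subset\cH$, let $\Lambda(J)\subset M$ be the
subgroup generated by the $e_w$ with $w\in J$. Let $\beta(J)$ consist of those
$w\in J$ for which $e_w$ is not a combination, in $\Lambda(J)\otimes k$, of the
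vectors given by earlier elements of $J$. Then $\Lambda(\beta(J))$ has finite
index in $\Lambda(J)$, this index is invertible in $k$, and
$|\beta(J)|=\dim U_J$. For $J\subset J'$, linear relations are preserved by the
map $\Lambda(J)\otimes k\to\Lambda(J')\otimes k$. Hence
\begin{equation}\label{monotone}
\beta(J')\subset\beta(J)\cup(J'\setminus J).
\end{equation}

\smallskip
\emph{Step 2. Thresholds.}
The edges at a vertex generate the tangent cone of $Q$. So there is
$\delta\in(0,1/2]$ such that, for every vertex $v$, the polytope $v+\delta(Q-v)$
lies in the convex hull of $v$ and its neighbors. It follows that if
$\eta\in N_\RR$ and $h_\eta(v)>0$, then $v$ has a neighbor $v'$ with
$h_\eta(v')\leq(1-\delta)h_\eta(v)$.

Define a piecewise linear map $\omega:N_\RR\to\RR^{\cH}$ by
$$\omega_w(\eta)=\max\{h_\eta(v_w),\ \tfrac12h_\eta(v_w+e_w)\}.$$
The projection of its image to any $n+1$ coordinates is closed and nowhere
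dense. We can therefore choose numbers $\theta_w\in(1,1+\delta/3)$ and
$\epsilon\in(0,\delta/3)$ such that, for every $\eta$, the sets
$$J^-=\{w\mid\omega_w(\eta)\leq\theta_w-\epsilon\},\qquad
J^+=\{w\mid\omega_w(\eta)<\theta_w+\epsilon\}$$
satisfy $|J^+\setminus J^-|\leq n$.

Consider the graph formed by the vertices of $Q$ and the edges having a
half-edge in $J^-$. It contains the edges of the bottom face for $\eta$. Let
$V_0$ be the vertex set of the component containing the bottom vertices. We
claim that $V_0$ contains every vertex $v$ with $h_\eta(v)\leq1+2\delta/3$.
Indeed, if $h_\eta(v)>0$, choose $v'$ as above, and let $w$ be the half-edge at
$v'$ pointing to $v$. Then
$$\omega_w(\eta)\leq(1-\delta)h_\eta(v)\leq1-\delta/3,$$
so $w\in J^-$, and we continue from $v'$. In particular, $v_w\in V_0$ for all
$w\in J^+$, and $I_w\subset\conv(V_0)$ for all $w\in J^-$.

\smallskip
\emph{Step 3. The map $\Psi$.}
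For $t\in\RR^{\cH}$ put $J(t)=\{w\mid t_w<\theta_w\}$. Let $O_w$ be the set of
those $t$ for which $t_w=\theta_w$ or $w\in\beta(J(t))$. Using the maximum norm,
define
$$\lambda_w(\eta)=\max\{0,\ 1-\epsilon^{-1}{\rm dist}(\omega(\eta),O_w)\}.$$
If $t$ is at distance less than $\epsilon$ from $\omega(\eta)$, then
$J^-\subset J(t)\subset J^+$. By \eqref{monotone}, the support of
$\lambda(\eta)$ is contained in $\beta(J^-)\cup(J^+\setminus J^-)$. In
particular, $|\lambda(\eta)|\leq2n$.

Let $\varphi_v(\eta)$, for $v$ a vertex of $Q$, be proportional to
$\max\{0,\frac12-h_\eta(v)\}$, with $\sum_v\varphi_v=1$. Put $R=L+(b-4n-3)A$ and
$$\Psi(\eta)=\sum_w\lambda_w(\eta)(2v_w+e_w)
+\sum_v\varphi_v(\eta)\big((4n+3-2|\lambda(\eta)|)v+R_v\big).$$
This is a continuous map to $\Omega$. The point $\Psi(\eta)$ is the sum of a
point of $P_R$ and a combination of points of $Q$ with total coefficient $4n+3$.
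All these points lie in $\conv(V_0)$, except possibly the $v_w+e_w$ with
$w\in J^+\setminus J^-$, whose total coefficient is at most $n$. Consequently,
\begin{equation}\label{fits}
\begin{gathered}
(S,V)\text{ fits }\Psi(\eta)\text{ whenever }V\supset V_0,\ |S|\leq n+1,\\
\text{and }\lambda_w(\eta)=1\text{ for all }w\in S.
\end{gathered}
\end{equation}

We have $h_\eta\leq4$ at all the points of $Q$ which occur in $\Psi(\eta)$.
Moreover, if $sA-R$ is nef, then $\eta(R_v)-\psi_R(\eta)\leq s\,h_\eta(v)$.
Hence $\eta(\Psi(\eta))-\min_\Omega\eta$ is bounded on $N_\RR$. So for $x$ in a
compact subset of the interior $\Omega^\circ$, we have $\eta(\Psi(\eta)-x)<0$
for all $\eta$ outside a bounded set. It follows that $\Psi$ is proper over
$\Omega^\circ$, and that on a large sphere $\Psi-x$ is homotopic, through
nonvanishing maps, to a linear isomorphism. With suitable orientations, $\Psi$
thus has degree one over $\Omega^\circ$.

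\smallskip
\emph{Step 4. Classes along $\Psi$.}
Fix $\eta$ and put $x=\Psi(\eta)$. Let $J^\circ=J(\omega(\eta))$ and
$J^\bullet=\{w\mid\omega_w(\eta)\leq\theta_w\}$. We have $\lambda_w(\eta)=1$ for
all $w\in\beta(J^\circ)\cup(J^\bullet\setminus J^\circ)$. By \eqref{monotone},
this set contains $\beta(J)$ whenever $J^\circ\subset J\subset J^\bullet$.

Every set $S$ in this step is contained in
$\beta(J^\circ)\cup(J^\bullet\setminus J^\circ)$ and satisfies
$U_S\supset U_{J^-}$. It thus determines a frame $(S,V)$ with $V\supset V_0$,
and we drop $V$ from the notation. By \eqref{fits}, all the fitting conditions
in Proposition~\ref{classes} hold.

Let $v$ be a bottom vertex for $\eta$. For $J^\circ\subset J\subset J^\bullet$,
the coset $L_v+\Lambda(J)$ does not depend on $v$. Let $\kappa_J$ be the average
of the classes $\kappa_x(\beta(J),y)$, where $y$ runs over this coset modulo
$\Lambda(\beta(J))$. The average makes sense by Step~1 and
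Proposition~\ref{classes}(i), and it has degree one.

We claim that $\kappa_J$ is independent of $J$. It is enough to compare $J$ with
$J'=J\cup f$, where $f\notin J$. Put $S=\beta(J)\cup f$. It contains
$\beta(J')$ by \eqref{monotone}, and it has at most one more element. By
Proposition~\ref{classes}(ii), we may replace $\beta(J)$ and $\beta(J')$ by $S$
in each term of the two averages. The homomorphisms
$$\Lambda(J)/\Lambda(\beta(J))\longrightarrow\Lambda(J')/\Lambda(S)
\longleftarrow\Lambda(J')/\Lambda(\beta(J'))$$
are surjective. Hence both $\kappa_J$ and $\kappa_{J'}$ equal the average of
$\kappa_x(S,y)$ over $L_v+\Lambda(J')$ modulo $\Lambda(S)$. This proves the
claim. We denote the common value by $\tilde\kappa(\eta)$.

If $\eta'$ is close to $\eta$, then $J(\omega(\eta'))$ lies between $J^\circ$
and $J^\bullet$, and the bottom vertices for $\eta'$ are bottom vertices for
$\eta$. By the claim and Proposition~\ref{classes}(iii), $\tilde\kappa(\eta')$
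maps to $\tilde\kappa(\eta)$.

\smallskip
\emph{Step 5. The push-forward.}
Given $x\in\Omega$, choose an open ball $\mathcal U$ around $x$ such that
$\Gamma(x')\subset\Gamma(x)$ for all $x'\in\mathcal U$. By Step~4, the image of
$\tilde\kappa(\eta)$ in $H_0(\Gamma(x))$ is a locally constant function on
$\Psi^{-1}(\mathcal U\cap\Omega^\circ)$. The set on which it takes a given value
$\alpha$ is open and closed there. It therefore maps properly to the connected
open set $\mathcal U\cap\Omega^\circ$, with some degree $n_\alpha$. Only
finitely many $n_\alpha$ are nonzero, and their sum is one. We put
$\kappa(x)=\sum_\alpha n_\alpha\alpha$.

These degrees are additive, and they can be computed over any nonempty open
subset of $\mathcal U\cap\Omega^\circ$. Hence $\kappa(x)$ does not depend on
$\mathcal U$, and $\kappa(x')$ maps to $\kappa(x)$ for every
$x'\in\mathcal U\cap\Omega$.
\end{proof}

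\section{The vanishing theorem}

For $r\geq1$, let $\pi_r:X_r\to X$ be the finite toric morphism given by the
inclusion $M\subset\frac1rM$. We use the same letter for a divisor and its
pull-back. A divisor $B$ is Cartier on $X_r$ when $r$ is sufficiently divisible.
If $B$ is also nef, then $H^0(X_r,B)$ has the basis $\chi^u$, with
$u\in P_B\cap\frac1rM$. The next proposition is our substitute for the lemma of
Castelnuovo and Mumford.

\begin{proposition}\label{multiplication}
Assume \eqref{standing}. Let $H=(L+bA)/s$ for some integer $s\geq1$, and suppose
that $A$ and $H$ are Cartier on $X_r$. Let $\F$ be a vector bundle on $X_r$ with
$$H^1(\F(-A))=0\quad\text{and}\quad H^j(\F(-bA-jH))=0\ \text{ for }2\leq j\leq n.$$
Then $H^0(X,L)\otimes H^0(X_r,\F)\to H^0(X_r,\F(L))$ is surjective.
\end{proposition}

\begin{proof}
We work on $X_r$. Let $\mathcal V_0=H^0(X,L)\otimes\O$, with basis $[y]$ for
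$y\in P\cap M$. Let $\mathcal V_1$ be the direct sum of one copy of $\O(-A)$ for
each one-dimensional cube $(y,\{w\})$. We map this copy to $\mathcal V_0$ by
$$\chi^{v_w}[y+e_w]-\chi^{v_w+e_w}[y].$$
The composition $\mathcal V_1\to\mathcal V_0\to\O(L)$ is zero. If $B$ is Cartier
on $X_r$ and $B-A$ is nef, then the part of weight $x$ in the cokernel of
$H^0(\mathcal V_1(B))\to H^0(\mathcal V_0(B))$ is $H_0(\Gamma(x,B))$.

The $s$-th power of the irrelevant ideal of $\Sym H^0(X_r,H)$ has a linear
resolution. We sheafify it, pull it back by the morphism defined by $H$, and
twist. This gives an exact complex
$$\cdots\to\E_2\to\E_1\to\E_0\to\O(L)\to0,$$
in which $\E_j$ is a direct sum of copies of $\O(-bA-jH)$. Each summand of
$\E_0$ maps to $\O(L)$ by a monomial $\chi^x$, with $x\in\Omega$. Choose a chain
$\sum c_y[y]$ representing the class $\kappa(x)$ of Proposition~\ref{family},
and map this summand to $\mathcal V_0$ by $\sum c_y\chi^{x-y}[y]$. Since
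$\sum c_y=1$, we get a map $\E_0\to\mathcal V_0$ over $\O(L)$.

We claim that it lifts to a map $\E_1\to\mathcal V_1$. For $z\in\Omega+P_H$ and
$x$ in the convex set $\Omega\cap(z-P_H)$, we have
$\Gamma(x)\subset\Gamma(z,bA+H)$. The image of $\kappa(x)$ in
$H_0(\Gamma(z,bA+H))$ is locally constant in $x$, hence equal to a fixed class
$\alpha_z$. A summand of $\E_1$ gives a section $\sigma$ of $\E_0(bA+H)$. The
part of weight $z$ in the image of $\sigma$ in $H^0(\mathcal V_0(bA+H))$ has
class $a_z\alpha_z$, where $a_z$ is the coefficient of $\chi^z$ in the image of
$\sigma$ in $H^0(L+bA+H)$. The latter image is zero. So the former comes from
$H^0(\mathcal V_1(bA+H))$, which proves the claim.

Using the composition $\E_2\to\E_1\to\mathcal V_1$, we form the complex
$$\mathcal V:\qquad\cdots\to\E_3\to\E_2\to\mathcal V_1\to\mathcal V_0.$$
The quasi-isomorphism $\E\to\O(L)$ factors through $\mathcal V$. Hence the
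zeroth hypercohomology of $\F\otimes\mathcal V$ surjects onto $H^0(\F(L))$. By
the hypothesis on $\F$, this hypercohomology is a quotient of
$H^0(\F\otimes\mathcal V_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
The conditions \eqref{standing} hold, and $b\leq\ell$. Write
$$H^i(q,B)=H^i(X_r,\pi_r^*(\wedge^qM_L)\otimes\O(B)),$$
where $B$ is Cartier on $X_r$. This group is a direct summand of the
corresponding group for any multiple of $r$, so we may enlarge $r$ at will. It
has $H^i(X,\wedge^qM_L\otimes\O_X(\lfloor B\rfloor))$ as a direct summand.
Adding to $B$ a small effective ample divisor does not change
$\lfloor B\rfloor$. It is therefore enough to prove that $H^i(q,B)=0$ for all
$i\geq1$ and all $r$ whenever $B-(b+q-2)A$ is ample.

We use induction on $q$. The case $q=0$ holds since $B$ is nef. For $q\geq1$ we
use the exact sequence
\begin{equation}\label{wedge}
0\to\wedge^qM_L\to\wedge^qH^0(L)\otimes\O_X\to\wedge^{q-1}M_L\otimes\O_X(L)\to0.
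\end{equation}
For every nef $B'$ it gives
\begin{equation}\label{shift}
H^i(q,B')\simeq H^{i-1}(q-1,B'+L)\quad\text{for }i\geq2.
\end{equation}
This settles the case $i\geq2$.

For $i=1$, put $\F=\pi_r^*(\wedge^{q-1}M_L)\otimes\O(B)$. It is enough to show
that the map
$$H^0(X,L)\otimes H^0(X_r,\F)\to H^0(X_r,\F(L))$$
is surjective. Indeed, the product of $a\in H^0(X,L)$ and $\sigma\in H^0(\F)$ is
the image of $a\wedge\sigma$ under the second map in \eqref{wedge}. For $q=1$
the surjectivity follows from Proposition~\ref{covering} with $D=L$, since
$b-1\geq n$.

For $q\geq2$ we check the hypotheses of Proposition~\ref{multiplication}. We
have $H^1(\F(-A))=0$ by induction. Put $B_j=B-bA-jH$, and take $s$ so large that
$B_j-(q-2)A$ is ample for $2\leq j\leq n$. Then \eqref{shift} gives
$$H^j(\F(-bA-jH))=H^j(q-1,B_j)\simeq H^{j-1}(q-2,B_j+L).$$
The last group is zero by induction, because $L-bA$ is nef.
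\end{proof}

{\bf Remark.} The coefficient $n+q-1$ is optimal for every $q\geq1$. Let
$X=\PP^n$, with coordinate hyperplanes $D_0,\ldots,D_n$, and let $A=D_0$. The
divisor $B=(q-2)D_0+(1-\epsilon)\sum_iD_i$ has degree arbitrarily close to
$n+q-1$, and $\lfloor B\rfloor$ has degree $q-2$. The group
$H^1(\wedge^qM_L\otimes\O(q-2))$ is the homology of a Koszul complex. The
monomials in two of the coordinates span a direct summand of this complex, which
is the corresponding complex for a line. On a line, $\wedge^qM_L\otimes\O(q-2)$
is a nonzero sum of copies of $\O(-2)$ as soon as $\deg L\geq q$. So the group
does not vanish.

\section{Mukai's conjecture on toric varieties}

We use two known facts. First, a globally generated line bundle $L$ satisfies
$N_p$ if
$$H^1(\wedge^qM_L\otimes\O_X(jL))=0\quad\text{for all }q\leq p+1\text{ and }j\geq1$$
(see \cite{EL}). This criterion comes from the Koszul complex and holds in every
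characteristic. Second, if $D'$ is a divisor with $K_X\leq D'\leq0$, then every
extremal ray of the cone of curves of $X$ contains an invariant curve $C$ with
$-(D'\cdot C)\leq n+1$ \cite[Theorem~0.1]{Fj1}. Hence $D'+(n+1)A$ is nef
whenever $A$ has degree at least one on all invariant curves.

\begin{proof}[Proof of Theorem~\ref{main}]
We begin with a construction common to (1) and (3). Suppose that
$(D\cdot C)\geq t$ for all invariant curves, where $t\geq n+1$ is an integer,
and put $A=D/t$. Then $L-(t-n-1)A=D'+(n+1)A$ is nef. In particular, $L$ is nef.
For $j\geq1$ put
$$B_j=(t-1)A+\Big(j-1+\frac1t\Big)L=jL-\Big(1-\frac1t\Big)D'.$$
Then $B_j-(t-1)A$ is nef and $\lfloor B_j\rfloor=jL$.

(1) Since $N_{p+1}$ implies $N_p$, we may assume that $p\geq3n+2$. We take
$t=n+1+p$. Theorem~\ref{vanishing} applies with $\ell=p$ and $b=n+1$. For
$q\leq p+1$ we have $n+q-1\leq t-1$, so taking $B=B_j$ gives the required
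vanishing.

(2) Let $\ell$ be the least degree of $L$ on an invariant curve, and put
$A=L/\ell$. For $p=0$ the assertion follows from Proposition~\ref{covering},
with $D=L$ and $B=jL$. If $p\geq1$, then $\ell\geq2n+2$. The two inequalities in
the hypothesis say precisely that $\ell\geq b+p-1$, where
$b=\max\{n+1,4n+3-\ell\}$. We conclude by Theorem~\ref{vanishing} with $B=jL$.

(3) We take $t=n+1$. Let $x$ be a lattice point of $(j+1)P_L$, with $j\geq1$.
Then $x\in P_L+P_{B_j}$. We apply Proposition~\ref{covering} with $B_1$ in place
of $D$ and with $B=B_j$. It gives $y\in P_{B_1}\cap M=P_L\cap M$ such that
$x-y\in P_{B_j}\cap M=jP_L\cap M$. Hence the section ring of $L$ is generated in
degree one.
\end{proof}

{\bf Remark.} For $p<3n+2$, the argument for (1) with $\ell=t-n-1$ gives $N_p$
under the weaker assumption that $(D\cdot C)\geq t$ for an integer
$t\geq\max\{3n+3,\,(5n+p)/2+2\}$.

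\end{document}
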